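\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\p}[1]{\mathbf P\left\{#1\right\}}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\I}[1]{\mathbf 1_{[#1]}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\epsilon}
\newcommand{\hd}{h^{\downarrow}}
\newcommand{\hu}{h^{\uparrow}}
\newcommand{\Cat}{\operatorname{Cat}}
\newcommand{\h}{\operatorname{ht}}

\begin{document}
\title{Stable spheres are spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60D05, 05C80, 60F17, 60J80}

\begin{abstract}
We study random planar maps with $n$ edges and with vertices of high degree: the duals of critical bipartite Boltzmann maps of index $\alpha\in(3/2,2]$. Let $d=\alpha/(\alpha-3/2)$. We prove that, with distances divided by $n^{1/d}$, these maps are tight for the Gromov--Hausdorff--Prokhorov topology, and that every subsequential limit is almost surely a topological sphere of Hausdorff dimension $d$.

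This gives the existence, dimension and topology of the ``stable spheres'' predicted by Budd and Curien. We do not prove that the limit is unique.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Given non-negative reals $q=(q_k,k\ge1)$, the \emph{weight} of a rooted bipartite planar map is the product of $q_{\deg(f)/2}$ over its faces $f$. Write $M_n$ for a map with $n$ edges, chosen with probability proportional to its weight; we only consider $n$ for which this makes sense. Let $G_n$ be the dual of $M_n$, so that $q$ acts on the vertex degrees of $G_n$. Write $\operatorname{dist}$ for the graph distance in $G_n$, and $\pi_n$ for the measure giving mass $\deg(u)/2n$ to each vertex $u$.

We assume throughout that $\gcd\{k:q_k>0\}=1$, and that for some $R>0$ the numbers
\[
\mu(0)=\frac1R,\qquad \mu(k)=\binom{2k-1}{k}q_kR^{k-1}\quad(k\ge1)
\]
form a probability distribution with mean one. This is the usual criticality condition. We also assume that either $\mu([k,\infty))\sim ck^{-\alpha}$ for some $c>0$ and $\alpha\in(3/2,2)$, or else $\mu$ has finite variance, in which case we set $\alpha=2$. Let
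\[
\theta=\alpha-\frac12\in(1,3/2],\qquad d=\frac{\alpha}{\theta-1}\in[4,\infty).
\]
Our main result is the following.

\begin{thm}\label{thm:main}
The spaces $(V(G_n),n^{-1/d}\operatorname{dist},\pi_n)$ are tight for the Gromov--Hausdorff--Prokhorov topology. Every subsequential limit is almost surely homeomorphic to the two-dimensional sphere, and has Hausdorff and Minkowski dimensions equal to $d$.
\end{thm}

Behind Theorem~\ref{thm:main} are two non-asymptotic bounds on the volumes of balls. We identify the edges of $M_n$ with those of $G_n$, and measure distances between edges in the line graph of $G_n$. Write $B_r(g)$ for the set of edges at distance at most $r$ from the edge $g$, and $g_0$ for the root edge.

\begin{thm}\label{thm:lower}
There is $C=C(q)$ such that for all $n$ and all $x\ge1$, the following holds with probability at least $1-e^{-x}$. For every edge $g$ and every $v\in[1,n]$,
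\[
|B_r(g)|\ge v,\qquad\text{where } r=C\big(x+\log(n/v)\big)v^{1/d}.
\]
\end{thm}

Taking $v=n$ shows that $\operatorname{diam}(G_n)/n^{1/d}$ has uniformly exponential tails. The next theorem shows that the exponent $d$ cannot be improved.

\begin{thm}\label{thm:upper}
There is $C=C(q)$ such that $\p{|B_r(g_0)|\ge xr^d}\le Cx^{-1/4}$ for all $n$ and all $r,x\ge1$.
\end{thm}

Distances in $M_n$ itself are encoded by labelled trees, and are well understood. For $2p$-angulations, the dimension and topology of subsequential limits were found by Le Gall \cite{LG} and by Le Gall and Paulin \cite{LGP}. For large faces, subsequential limits were constructed by Le Gall and Miermont \cite{LGM} and identified by Curien, Miermont and Riera \cite{CMR}. These encodings do not track dual distances. The duals of triangulations and quadrangulations, which converge to the Brownian sphere, were treated by other means in \cite{CLG,Leh}.

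The study of the duals for $\alpha<2$ was begun by Budd and Curien \cite{BC}. Their parameter is $a=\alpha+1/2$, and our assumptions cover the whole of their dilute phase $2<a<5/2$. They showed that in the infinite map, the filled-in ball of radius $r$ around the root has volume of order $r^d$, and predicted scaling limits which they named stable spheres. The restriction $\alpha>3/2$ is needed, since for $\alpha\le3/2$ volume growth is faster than polynomial \cite{BC,BCM}.

Later work describes these maps as seen from the root. The slicing at heights converges to a growth-fragmentation \cite{BBCK}; see also \cite{BCR}. Kammerer \cite{Kam} found the limit of the first-passage geodesics to the root, bounded diameters, and constructed candidates for the limit space. Distances from one point do not control covering numbers, however, and we know of no earlier proof of tightness for any $\alpha<2$.

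Our approach comes from Addario-Berry's work \cite{AB} on Galton--Watson trees. There the height is bounded by the sum of the reciprocals of the breadth-first queue lengths, and this sum is estimated one scale at a time. Section~\ref{sec:prelim} describes the exploration that replaces breadth-first search, and Section~\ref{sec:overview} proves the analogous bound and outlines the rest of the paper.

\subsection{Preliminaries}\label{sec:prelim}
The letters $c,C$ denote positive constants which depend only on $q$ unless we say otherwise, and $\asymp$ means equality up to such constants.

Let $W(\ell,m)$ be the total weight of bipartite maps with $m$ edges whose root face has degree $2\ell$, where the root face now carries no weight. Set $W(0,m)=\I{m=0}$. When $W(\ell,m)>0$, write $M(\ell,m)$ for the corresponding random map. By Tutte's formula \cite{Tut}, for $\ell\ge 1$ the number of such maps with $n_k$ non-root faces of degree $2k$ for each $k$ is
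\[
\ell\binom{2\ell}{\ell}\frac{(m-1)!}{V!}\prod_k\frac1{n_k!}\binom{2k-1}{k}^{n_k},
\]
where $m=\ell+\sum_kkn_k$, and $V=m+1-\sum_kn_k$ is the number of vertices.

Let $\tau_j$ be the total size of the first $j$ trees in a sequence of independent Galton--Watson trees with offspring law $\mu$, and let $f_j(t)=\p{\tau_j=t}$. The series $T(z)=R\,\bE z^{\tau_1}$ satisfies $T=z\big(1+\sum_kq_k\binom{2k-1}{k}T^k\big)$. Lagrange inversion therefore turns Tutte's formula into
\begin{equation}\label{eq:W}
W(\ell,m)=\Cat(\ell)\,\omega(\ell,m)\,[z^{m+1}]T^{\ell+1}=\Cat(\ell)\,\omega(\ell,m)\,R^{\ell+1}f_{\ell+1}(m+1).
\end{equation}
Here $\Cat(\ell)=\binom{2\ell}{\ell}/(\ell+1)$, and $\omega(\ell,m)=\ell/m$ except that $\omega(0,0)=1$. Let $W_\ell(z)=\sum_mW(\ell,m)z^m$, and let $W^\bullet_\ell(z)$ be the same series for maps with a marked vertex. The same computation gives the familiar identity
\begin{equation}\label{eq:pointed}
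W_\ell^\bullet(z)=\binom{2\ell}{\ell}T(z)^\ell .
\end{equation}

We explore $\fm_0=M(\ell,m)$ using the peeling by layers of \cite{Bud,BC}; see \cite{Cur} for background. The \emph{label} of a face is its dual distance from the root face, and $\h(\fm_0)$ is the largest label. Each side of an edge inherits the label of its face, and the label of an edge is the smaller label of its two sides.

We construct connected submaps $\fm_0\supset\fm_1\supset\cdots$, each with an outer face, which for $\fm_0$ is the root face. Let $2P_i$ be the length of the boundary of $\fm_i$, let $N_i$ be its number of edges, and let $H_i$ be the least label of a side on its boundary. We call $(P_i,N_i)$ the \emph{size} of $\fm_i$; note that $P_i\le N_i$. While $N_i\ge2$, choose a boundary side of label $H_i$, by a fixed rule depending only on the positions of such sides along the boundary, and delete its edge. There are two cases.
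\begin{itemize}
\item The other side belongs to an inner face of degree $2k$. This face is \emph{exposed}, and joins the outer face. The new size is $(P_i+k-1,N_i-1)$.
\item The edge is a bridge. We keep the component with more edges (the left one in case of a tie), and \emph{discard} the other.
\end{itemize}
The \emph{pieces} at time $i$ are $\fm_i$ and the components discarded so far. Every non-root face which has not been exposed is an inner face of exactly one piece.

A dual path from the root face to an inner face of $\fm_i$ must cross the boundary of $\fm_i$. Hence the edges of $\fm_i$ have labels at least $H_i$, and a face exposed at step $i$ has label $H_i+1$. By induction, all boundary labels lie in $\{H_i,H_i+1\}$. So $H_{i+1}-H_i\in\{0,1\}$, and whenever $H$ increases, all boundary labels become equal. A \emph{layer} is a maximal time interval on which $H$ is constant. Within a layer, the number of boundary sides of least label strictly decreases.

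Let $\cF_i$ record the sizes of all maps met up to time $i$, and which component was kept at each bridge. Edge deletion is the bijection behind Tutte's equation. Consequently, given $\cF_i$, the pieces are independent, and a piece of size $(\ell,m)$ has the law of $M(\ell,m)$. In particular, the exploration starts afresh with each layer. If $\fm_i$ has size $(\ell,m)$, then
\begin{equation}\label{eq:steps}
\frac{q_kW(\ell+k-1,m-1)}{W(\ell,m)}\qquad\text{and}\qquad\frac{W(\ell_1,m_1)W(\ell_2,m_2)}{W(\ell,m)}
\end{equation}
are, respectively, the probability of exposing a face of degree $2k$, and that of finding a bridge with left and right components of sizes $(\ell_1,m_1)$ and $(\ell_2,m_2)$. Here $\ell_1+\ell_2=\ell-1$ and $m_1+m_2=m-1$. We write $\bP_i$ and $\bE_i$ for conditioning on $\cF_i$.

Doubling the root edge of $M_n$ creates a face of degree two, and turns $M_n$ into $M(1,n+1)$. The label of an edge is then its distance from $g_0$, so exactly $|B_r(g_0)|+1$ edges have label at most $r$. Finally, the law of $M_n$ is invariant under uniform re-rooting, so for non-negative functions $F$ of a map and an edge,
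\begin{equation}\label{eq:reroot}
\bE\sum_gF(M_n,g)=n\,\bE F(M_n,g_0).
\end{equation}

\subsection{Proof overview}\label{sec:overview}
The perimeter plays the role of the queue length in \cite{AB}. One step can now remove a large part of the queue, so we add a term to the reciprocal and set
\[
\kappa_i=\frac1{P_i}+\log^+\frac{P_i}{P_{i+1}} .
\]
As in \cite[Section 1.2]{AB}, layers in which the queue grows quickly are paid for by steps at which it shrinks.

\begin{prop}\label{prop:ht}
At every time $t$ of the exploration, $H_t\le4\sum_{i<t}\kappa_i+2\log P_t$.
\end{prop}
\begin{proof}
Step $i$ removes one side from the boundary if it exposes a face, and $2(P_i-P_{i+1})$ sides otherwise. In both cases it removes at most $2P_i\kappa_i$ sides. During a completed layer $[s,s')$, all $2P_s$ initial sides are removed. If $P_i\le2P_s$ throughout the layer, it follows that $\sum_{s\le i<s'}\kappa_i\ge1/2$. If not, then $\sum_{s\le i<s'}\log^+(P_{i+1}/P_i)\ge\log2>1/2$. Summing over layers,
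\[
\frac{H_t}2\le\sum_{i<t}\kappa_i+\sum_{i<t}\log^+\frac{P_{i+1}}{P_i}\le2\sum_{i<t}\kappa_i+\log\frac{P_t}{P_0}.\qedhere
\]
\end{proof}

Roughly, the perimeter spends $b^\theta$ steps at scale $b$. Each of these steps adds about $1/b$ to the height and discards about $b^{1/2}$ edges. So scale $b$ contributes height $b^{\theta-1}$ and volume $b^\alpha$, which explains the value of $d$. We prove the required halves of this picture uniformly over all sizes $(\ell,m)$. The uniformity lets us apply the same bounds inside the discarded pieces, and so pass from filled-in balls to true balls.

Section~\ref{sec:forests} estimates a single step. Section~\ref{sec:scales} bounds the time spent at each scale and the probability of reaching a high scale early. Section~\ref{sec:volume} relates height to volume. The theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:conc} lists some questions.

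\section{Conditioned forests and single steps}\label{sec:forests}
Let $S_t$ be a sum of $t$ independent variables with law $\mu(\cdot+1)$. The cycle lemma gives $f_j(t)=(j/t)\p{S_t=-j}$. By the local limit theorem \cite[Theorem 4.2.1]{IL}, $t^{1/\alpha}\p{S_t=x}-\varphi(x/t^{1/\alpha})\to0$ uniformly in $x$, where $\varphi$ is a bounded, continuous and strictly positive density. Hence there is $K\ge2$ such that
\begin{equation}\label{eq:llt}
f_j(t)\le Cjt^{-1-1/\alpha}\ \text{ for all }j,t\ge1,\qquad f_j(t)\ge cjt^{-1-1/\alpha}\ \text{ if }t\ge Kj^\alpha .
\end{equation}
We record three consequences. First, with $I_j=[Kj^\alpha,2Kj^\alpha]\cap\mathbb Z$, we have $\p{\tau_j\in I_j}\ge c$. Second, $\bE e^{-\lambda\tau_1}\le\exp(-c\lambda^{1/\alpha})$ for $\lambda\le1$, and $\tau_1\ge1$, so
\begin{equation}\label{eq:inv}
\bE[1/\tau_j]=\int_0^\infty(\bE e^{-\lambda\tau_1})^j\,d\lambda\le Cj^{-\alpha}.
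\end{equation}
Third, by \eqref{eq:W}, the normalized weights $w(\ell,m)=(4R)^{-\ell}W(\ell,m)$ satisfy, for $\ell,m\ge1$,
\begin{equation}\label{eq:w}
w(\ell,m)\le C\ell^{1/2}m^{-2-1/\alpha},\qquad w(\ell,m)\ge c\ell^{1/2}m^{-2-1/\alpha}\ \text{ if }m\ge K(\ell+1)^\alpha .
\end{equation}

Write $\bQ_{k,N}$ for probability and expectation conditional on $\tau_k=N$. The next lemma holds however unlikely this conditioning is. Part (a) takes the place of the concentration function bound used in \cite{AB}.

\begin{lem}\label{lem:forest}
Suppose that $k\ge2$ and $f_k(N)>0$. Then
\begin{enumerate}
\item[(a)] $\bQ_{k,N}\{\tau_j\le4Kj^\alpha\}\ge c$ for $1\le j\le k/2$;
\item[(b)] $\bQ_{k,N}\{\tau_1=1\}\ge c$;
\item[(c)] $\bQ_{k,N}[1/\tau_j]\le C\big(j^{-\alpha}+k/(jN)\big)$ for $1\le j\le k$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $\bQ=\bQ_{k,N}$. For (a), condition further on $\tau_{2j}=t$. We may assume $t>4Kj^\alpha$. For $s\in I_j$, \eqref{eq:llt} gives $f_j(t-s)\ge cf_{2j}(t)$, so the conditional probability that $\tau_j=s$ is at least $cf_j(s)$. Now sum over $s\in I_j$.

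For (b), condition on $\tau_2=t$. The ratio $f_1(1)f_1(t-1)/f_2(t)$ is bounded below for large $t$, by \eqref{eq:llt}. It is positive for every possible $t$, since one tree can be grafted onto a leaf of the other.

For (c), call $j$ \emph{small} if $j\le k/2$ and $N\ge16Kkj^{\alpha-1}$, and suppose first that $j$ is small. Group the $k$ trees into blocks: the first $j$ trees, then further blocks of between $j$ and $2j$ trees. Let $Z_0=\tau_j,Z_1,Z_2,\ldots$ be the block sizes. Blocks of size less than $8Kj^\alpha$ have total size at most $N/2$.

Fix $s<Kj^\alpha$ and $s'\in I_j$. If $t\ge8Kj^\alpha$ then $t'=t+s-s'$ satisfies $\max(t/2,K(2j)^\alpha)\le t'\le t$. So \eqref{eq:llt} gives $tf_{j'}(t)\le Ct'f_{j'}(t')$ for $j\le j'\le2j$. Replacing $(Z_0,Z_i)=(s,t)$ by $(s',t')$, we obtain
\begin{align*}
\frac N2\,\bQ\{Z_0=s\}&\le\sum_{i\ge1}\bQ\big[Z_i\I{Z_0=s,\,Z_i\ge8Kj^\alpha}\big]\\
&\le C\frac{f_j(s)}{f_j(s')}\sum_{i\ge1}\bQ\big[Z_i\I{Z_0=s'}\big]\le CN\frac{f_j(s)}{f_j(s')}\,\bQ\{Z_0=s'\}.
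\end{align*}
Multiplying by $f_j(s')$ and summing over $s'\in I_j$ gives $\bQ\{\tau_j=s\}\le Cf_j(s)$ for all $s<Kj^\alpha$. By \eqref{eq:inv}, $\bQ[1/\tau_j]\le Cj^{-\alpha}$.

If no $j$ is small then $N<16Kk$, and (c) follows from $\tau_j\ge j$. Otherwise let $j_0$ be the largest small value. By exchangeability and Jensen's inequality, $\bQ[j/\tau_j]$ is non-increasing in $j$. So $\bQ[1/\tau_j]\le Cj_0^{1-\alpha}/j$ for $j>j_0$. By maximality, either $j_0\ge k/3\ge j/3$ or $j_0^{1-\alpha}\le Ck/N$, and (c) follows in both cases.
\end{proof}

Now suppose that $\fm_i$ has size $(\ell,m)$ with $m\ge2$. For $1\le j<\ell$ and $t\le(m+1)/2$, let $p(j,t)$ be the probability that step $i$ discards a component of size $(j-1,t-1)$, leaving size $(\ell-j,m-t)$. Insert \eqref{eq:W} in \eqref{eq:steps}, and use $\Cat(\ell)\asymp4^\ell(\ell+1)^{-3/2}$ and $m/4\le m-t\le m$. This gives
\begin{equation}\label{eq:split}
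p(j,t)\asymp\Big(\frac{\ell}{j(\ell-j)}\Big)^{1/2}\,\frac1t\,\bQ_{\ell+1,m+1}\{\tau_j=t\}\qquad(j\ge2),
\end{equation}
and the upper bound also holds for $j=1$.

Let $\Delta_i=N_i-N_{i+1}$. Given a threshold $v\ge1$, the \emph{gain} at step $i$ is $\gamma_i=\Delta_i$ if $\Delta_i\le v$, and $\gamma_i=1$ otherwise. Thus $\Gamma_t=\sum_{i<t}\gamma_i$ counts the deleted edges together with the edges of discarded pieces having at most $v-1$ edges.

\begin{lem}\label{lem:step}
If $\fm_i$ has size $(\ell,m)$ with $m\ge2$, then
\begin{enumerate}
\item[(a)] $\bE_i\Delta_i\asymp\ell^{1/2}$;
\item[(b)] $\bE_i\gamma_i\ge c\min(\ell,v^{1/\alpha})^{1/2}$, provided $v\le m/2$;
\item[(c)] $\bE_i\kappa_i\le C(1/\ell+\ell^{1/2}/m)$;
\item[(d)] $\bP_i\{\Delta_i>y\}\le C\ell^{1/2}y^{-1}\min(1,\ell y^{-1/\alpha})$ for $y\ge1$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $\bQ=\bQ_{\ell+1,m+1}$. The square roots in \eqref{eq:split} sum to $O(\ell^{1/2})$, which gives the upper bound in (a). For the lower bound, use that $\Delta_i\ge1$ and that, by exchangeability, $\bQ\{\tau_j\le(m+1)/2\}\ge1/2$ whenever $j\le\ell/2$.

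For (b), by Lemma~\ref{lem:forest}(a), each $j$ with $2\le j\le\ell/2$ and $4Kj^\alpha\le v$ contributes at least $cj^{-1/2}$ to $\bE_i\gamma_i$. Also, $\gamma_i\ge1$.

For (c), Lemma~\ref{lem:forest}(c) gives
\[
\bE_i\log^+\frac{P_i}{P_{i+1}}\le C\sum_{j<\ell}\log\Big(\frac\ell{\ell-j}\Big)\Big(\frac{\ell}{j(\ell-j)}\Big)^{1/2}\Big(j^{-\alpha}+\frac\ell{jm}\Big).
\]
The terms with $j\le\ell/2$ contribute at most $C\ell^{-1}\sum_jj^{1/2-\alpha}+C\ell^{1/2}/m$, and the series converges because $\alpha>3/2$. The other terms contribute at most $C\ell^{1/2}(\ell^{-\alpha}+1/m)$.

For (d), we may assume $y<m$. The bound $C\ell^{1/2}/y$ follows from (a), and it suffices if $m<K(\ell+1)^\alpha$. Otherwise, for $t\le(m+1)/2$, \eqref{eq:llt} gives
\[
\bQ\{\tau_j=t\}=\frac{f_j(t)f_{\ell+1-j}(m+1-t)}{f_{\ell+1}(m+1)}\le Cf_j(t).
\]
Since $\sum_{t>y}f_j(t)\le C\ell y^{-1/\alpha}$, the claim follows from \eqref{eq:split}.
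\end{proof}

\section{The perimeter, scale by scale}\label{sec:scales}
\subsection{Occupation times}
Applying edge deletion to maps with a marked vertex shows that for $\ell\ge1$,
\begin{equation}\label{eq:linear}
W^\bullet_\ell=z\sum_{k\ge1}q_kW^\bullet_{\ell+k-1}+2z\sum_{j=1}^{\ell}W_{j-1}W^\bullet_{\ell-j}.
\end{equation}
This equation is linear in $W^\bullet$, and that yields a supermartingale which limits returns to a scale.

\begin{lem}\label{lem:super}
The process $X_i=N_i(N_i+1)/P_i$ is a supermartingale.
\end{lem}
\begin{proof}
By \eqref{eq:pointed} and \eqref{eq:W}, for $\ell\ge1$,
\[
[z^m]\,W^\bullet_\ell T'=\Cat(\ell)(m+1)[z^{m+1}]T^{\ell+1}=\frac{m(m+1)}{\ell}W(\ell,m).
\]
Multiply \eqref{eq:linear} by $T'(z)$, extract the coefficient of $z^m$, and drop the non-negative term $j=\ell$. Dividing by $W(\ell,m)$ and comparing with \eqref{eq:steps}, we find that $X_i$ is at least the conditional mean of the sum of $m'(m'+1)/\ell'$, over the sizes $(\ell',m')\ne(0,0)$ of the one or two maps produced by step $i$. That sum is at least $X_{i+1}$.
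\end{proof}

\begin{prop}\label{prop:occ}
There is $c_0\in(0,1)$ such that the following holds. Explore $M(\ell,m)$, and let $\zeta=\min\{i:N_i\le m/2\}$. If $1\le b\le c_0m^{1/\alpha}$, then
\[
\bE\,\#\{i<\zeta:b\le P_i<2b\}\le Cb^\theta .
\]
\end{prop}
\begin{proof}
Consider a time $i<\zeta$ with $b\le P_i<2b$. We claim that if $c_0$ is small, which forces $m$ to be large, then
\begin{equation}\label{eq:jump}
\bP_i\{|X_{i+1}-X_i|\ge X_i/12\}\ge cb^{-\theta}.
\end{equation}
If $P_i\ge12$, sum \eqref{eq:split} over $j\in[P_i/3,P_i/2]$ and $t\le4Kj^\alpha$. For small $c_0$ all such $t$ are at most $N_i/10$, so these steps give $X_{i+1}\ge\frac32(\frac9{10})^2X_i>1.2X_i$. By Lemma~\ref{lem:forest}(a), their total probability is at least $cb\cdot b^{-1/2}\cdot b^{-\alpha}=cb^{-\theta}$. If $P_i<12$, fix $k\ge2$ with $q_k>0$. By \eqref{eq:steps} and \eqref{eq:w}, a face of degree $2k$ is exposed with probability at least $c$, and then $X_{i+1}\le\frac{11}{12}X_i$. This proves \eqref{eq:jump}.

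Let $Y_i=bX_i/m^2$ and $\psi(y)=1-e^{-y}$. Since $\psi$ is increasing and concave, $\psi(Y_i)$ is a supermartingale. At the times considered above we have $Y_i\in[1/8,2]$, so strict concavity and \eqref{eq:jump} give $\bE_i\psi(Y_{i+1})\le\psi(Y_i)-cb^{-\theta}$. As $0\le\psi\le1$, summing over $i$ completes the proof.
\end{proof}

\subsection{Reaching a high scale early}
Following Budd \cite{Bud}, define a measure on $\mathbb Z$ by
\[
\nu(k-1)=q_k(4R)^{k-1},\qquad\nu(-k)=2(4R)^{-k}W_{k-1}(1)\qquad(k\ge1).
\]
Let $\hd(\ell)=4^{-\ell}\binom{2\ell}\ell$ and $\hu(\ell)=\sum_{0\le i<\ell}\hd(i)$ for $\ell\ge0$, and extend both functions by zero. Then $\hu(\ell)\asymp\ell^{1/2}$ for $\ell\ge1$. The next lemma is known \cite{Bud,Cur}; we include a short proof.

\begin{lem}\label{lem:nu}
The measure $\nu$ is a probability distribution with mean zero, and $\nu\{k:|k|>y\}\le Cy^{-\theta}$ for $y>0$. Moreover, $\sum_k\nu(k)\hu(\ell+k)=\hu(\ell)$ for $\ell\ge1$.
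\end{lem}
\begin{proof}
For $k\ge1$ we have $\nu(k-1)\le Ck^{1/2}\mu(k)$. By \eqref{eq:W} and \eqref{eq:inv}, $\nu(-k)\le Ck^{-1/2}\bE[1/\tau_k]\le Ck^{-1-\theta}$. Since $\mu([k,\infty))\le Ck^{-\alpha}$, the tail bound follows, and $\sum_k|k|\nu(k)<\infty$.

At $z=1$, \eqref{eq:linear} reads $\sum_k\nu(k)\hd(\ell+k)/\hd(\ell)=1$ for $\ell\ge1$. The terms with $k<-\ell/2$ contribute $O(\ell^{-\theta})$. For the others, $\ell\,(\hd(\ell+k)/\hd(\ell)-1)$ is $O(|k|)$ and tends to $-k/2$ as $\ell\to\infty$. Hence $1=\nu(\mathbb Z)-\frac1{2\ell}\sum_kk\nu(k)+o(1/\ell)$, which gives the mass and the mean.

The same identity shows that $\sum_k\nu(k)(\hu(\ell+k)-\hu(\ell))$ does not depend on $\ell\ge1$. It tends to zero by dominated convergence, so it vanishes.
\end{proof}

\begin{prop}\label{prop:high}
Explore $M(1,n+1)$. Fix $\delta>0$ and $r,L\ge1$, and let $b=r^{1/(\theta-1)}$. Then, with $C$ depending also on $\delta$,
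\[
\p{\exists\, i:\ P_i\ge L,\ H_i\le r,\ N_i\ge\delta n}\le C(b/L)^{\theta/2}.
\]
\end{prop}
\begin{proof}
The \emph{history} up to time $t$ records $P_0,\ldots,P_t$ and which component was kept at each bridge. It determines the boundary labels. Let $\bP^\uparrow$ be the law on histories under which $P$ moves from $\ell$ to $\ell+k$ with probability $\nu(k)\hu(\ell+k)/\hu(\ell)$, and left and right are equally likely at each downward step.

Write \eqref{eq:steps} in terms of $w$. The ratios of $w$ telescope along the exploration, and by \eqref{eq:w} their product is at most $C\hu(P_t)$ when $N_t\ge\delta n$. Summing the remaining factors over the numbers of discarded edges gives at most $\nu(k)$ for a step $k\ge0$, and at most $\nu(k)/2$ for a step $k<0$ with a given side. So the probability that a given history occurs and $N_t\ge\delta n$ is at most $C$ times its $\bP^\uparrow$-probability. Let $\eta$ be the first time at which $P_i\ge L$ or $H_i>r$. It suffices to show that $\bE^\uparrow P_\eta^\beta\le Cb^\beta$, where $\beta=\theta/2$.

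Under $\bP^\uparrow$, the drift of $P^\beta$ at $\ell$ is
\[
\sum_{k>-\ell}\nu(k)\frac{\hu(\ell+k)}{\hu(\ell)}\big((\ell+k)^\beta-\ell^\beta\big).
\]
For $|k|\le\ell/2$, the factor multiplying $\nu(k)$ is $\beta\ell^{\beta-1}k+O(\ell^{\beta-2}k^2)$. For $k<-\ell/2$ it is negative. For $k>\ell/2$ it is $O(\ell^{-1/2}k^{\beta+1/2})$, and $\beta+1/2<\theta<2$. By Lemma~\ref{lem:nu}, the drift is at most $C\ell^{\beta-\theta}=C\ell^{-\beta}$.

In a layer starting at time $s$, the number of boundary sides of least label starts at $2P_s$, strictly decreases, and is always at most $2P_i$. So the sum of $P_i^{-\beta}$ over the layer is at most $CP_s^{1-\beta}$. Let $s_j$ be the time at which $H$ reaches $j$, and let $u=\max_{j\le r+1}\bE^\uparrow P_{s_j\wedge\eta}^\beta$. This is finite because $\eta\le2L(r+1)$. Since $1/2<\beta<1$, Jensen's inequality gives
\[
u\le1+C(r+1)u^{(1-\beta)/\beta}.
\]
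Thus $u\le Cr^{\beta/(2\beta-1)}=Cb^\beta$. As $\eta\le s_{\lfloor r\rfloor+1}$, we are done.
\end{proof}

\section{Relating height and volume}\label{sec:volume}
The following proposition combines the estimates for all scales.

\begin{prop}\label{prop:round}
Explore $M(\ell,m)$ with a threshold $v\in[1,m/100]$. Let $\sigma$ be the first time at which
\[
\Gamma_i\ge v,\qquad\text{or}\qquad N_i\le m/2,\qquad\text{or}\qquad P_i>100v .
\]
Then $\bE H_\sigma\le Cv^{1/d}$. In particular, there is $C_1$ such that $\p{H_\sigma<C_1v^{1/d}}\ge1/2$.
\end{prop}
\begin{proof}
We may assume $\sigma\ge1$. Apply Proposition~\ref{prop:ht} at time $\sigma-1$, and then Lemma~\ref{lem:step}(c). This gives
\[
\bE H_\sigma\le1+2\log(100v)+\frac Cm\,\bE\sum_{i<\sigma}P_i^{1/2}+C\,\bE\sum_{i<\sigma}\frac1{P_i}.
\]
Since $\sum_i\Delta_i\le m$, Lemma~\ref{lem:step}(a) shows that the third term is at most $C$.

For the last term, let $L=c_0v^{1/\alpha}$. Summing Proposition~\ref{prop:occ} over dyadic $b\le L$, the times with $P_i<L$ contribute at most $C\sum_bb^{\theta-1}\le CL^{\theta-1}$. At times with $P_i\ge L$, Lemma~\ref{lem:step}(b) gives $\bE_i\gamma_i\ge cL^{1/2}$. As $\Gamma_\sigma\le2v$, the expected number of such times is at most $CvL^{-1/2}$, and they contribute at most $CvL^{-3/2}$. Both contributions are $O(v^{1/d})$.
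\end{proof}

We will twice use the elementary bound
\begin{equation}\label{eq:elem}
\exp(-cyu^{-1/d})\le Cu\,e^{-cy/2}\qquad(y\ge1,\ 0<u\le1).
\end{equation}

\begin{prop}\label{prop:height}
For all sizes $(\ell,m)$ with $m\ge1$, and all $y\ge0$,
\[
\p{\h(M(\ell,m))>ym^{1/d}}\le Ce^{-cy}.
\]
\end{prop}
\begin{proof}
We associate to the map a number $Y$ and some \emph{children}. If $m\le200$, let $Y$ be its height, and give it no children. Otherwise, explore until the first time $i$ with $N_i\le0.99m$. Let $Y=H_i+1$, and let the children be the pieces at time $i$ which have at least one edge. Each child has at most $0.99m$ edges, and the height of the map is at most $Y$ plus the greatest height of a child.

Suppose that a layer begins with $m'>0.99m$ edges left, and apply Proposition~\ref{prop:round} with $v=m'/100$. The third alternative there is impossible, and either of the others ends the exploration. So each run of $\lceil C_1m^{1/d}\rceil$ layers ends the exploration with conditional probability at least $1/2$. Hence $\p{Y>ym^{1/d}}\le Ce^{-cy}$.

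Now repeat the construction in each child. The maps in generation $k$ have at most $m_k=0.99^km$ edges each, and at most $m$ edges in total. By \eqref{eq:elem} and a union bound, for $y\ge1$ the probability that one of them has $Y>y(k+1)m_k^{1/d}$ is at most $C(m/m_k)e^{-cy(k+1)}$. For large $y$, the sum of these bounds over $k\ge0$ is at most $Ce^{-cy}$. When none of these events occurs, the height is at most $\sum_ky(k+1)m_k^{1/d}\le Cym^{1/d}$.
\end{proof}

\begin{prop}\label{prop:ball}
Let $1\le v\le m$ and $x\ge1$. With probability at least $1-e^{-x}$, at least $v$ edges of $M(\ell,m)$ have label at most $C(x+\log(m/v))v^{1/d}$.
\end{prop}
\begin{proof}
Let $\xi$ be the first time at which $\Gamma_i\ge v$, or $P_i>100v$, or $N_i<100v$. Divide the exploration into rounds of $\lceil C_1v^{1/d}\rceil$ layers. By Proposition~\ref{prop:round}, in any round which begins before $\xi$, with conditional probability at least $1/2$ either $\xi$ occurs or $N$ is halved. Before $\xi$, it can be halved at most $\log_2(m/v)$ times. So the probability that $\xi$ does not occur in the first $k$ rounds is at most
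\[
\p{\mathrm{Bin}(k,1/2)\le\log_2(m/v)}\le(m/v)(3/4)^k .
\]
Thus $H_\xi\le C(x+\log(m/v))v^{1/d}$ with probability at least $1-e^{-x}/2$.

If $P_\xi>100v$, then more than $v$ edges on the boundary of $\fm_\xi$ have label at most $H_\xi+1$. If $N_\xi<100v$, then $\fm_\xi$ has at least $v$ edges, since $N_{i+1}\ge(N_i-1)/2$. In the remaining case, the deleted edges and the discarded pieces with at most $v-1$ edges account for between $v$ and $2v$ edges.

In the last two cases, we have therefore found $v$ edges which are either deleted or lie in an $\cF_\xi$-measurable family of pieces with at most $100v$ edges in total. Their labels are at most $H_\xi+1$ plus the greatest height of a piece in the family. By Proposition~\ref{prop:height} and \eqref{eq:elem}, for $y\ge1$ this height exceeds $y(100v)^{1/d}$ with conditional probability at most $Ce^{-cy}$. Take $y$ to be a large multiple of $x$.
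\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}
\subsection{Volumes of balls}
The passage from one root to all edges is a familiar bootstrap over scales; compare the lower mass bound in \cite{ANS}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $v_k=2^{-k}n$, and let $k^*$ be the least $k$ with $v_k\le1$. For $k<k^*$ let $r_k=C(x+k)v_k^{1/d}$, and call $g$ \emph{$k$-thin} if $|B_{r_k}(g)|<v_k$. Apply Proposition~\ref{prop:ball} to $M(1,n+1)$ with $v=v_k+1$. If $C$ is large enough, then $g_0$ is $k$-thin with probability at most $e^{-x-2k}/3$. By \eqref{eq:reroot} and Markov's inequality, outside an event of probability $\sum_k2^{k+1}e^{-x-2k}/3\le e^{-x}$, for every $k<k^*$ there are fewer than $v_{k+1}$ edges which are $k$-thin.

In that case, let $s_k=\sum_{k\le j<k^*}r_j$. We show by downward induction that $|B_{s_k}(g)|\ge v_k$ for all $g$. This is clear for $k=k^*$. If it holds for $k+1$, then $B_{s_{k+1}}(g)$ contains an edge $g'$ which is not $k$-thin, and $B_{r_k}(g')\subset B_{s_k}(g)$. This completes the induction. Finally, $s_k\le C(x+k)v_k^{1/d}$, and for $v\in[1,n]$ we choose $k$ with $v\le v_k<2v$.
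\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We may assume $xr^d\le n$. Explore $M(1,n+1)$, and let $b=r^{1/(\theta-1)}$ and $L=x^{1/2}b$. Let $\eta$ be the first time at which $H_i>r$, or $P_i\ge L$, or $N_i\le N_0/2$. Then $\eta\le2L(r+1)$, so Lemma~\ref{lem:step}(a) gives
\[
\bE[N_0-N_\eta]\le CL^{3/2}r=Cx^{3/4}r^d .
\]
Hence $N_0-N_\eta<xr^d/2$ outside an event of probability $Cx^{-1/4}$, and then $N_\eta>N_0/2$. By Proposition~\ref{prop:high}, the probability that $N_\eta>N_0/2$ and $H_\eta\le r$ is at most $Cx^{-\theta/4}$. If neither exception occurs, then all edges of $\fm_\eta$ have labels greater than $r$, so $|B_r(g_0)|\le N_0-N_\eta<xr^d$.
\end{proof}

\subsection{Faces and bottlenecks}
To identify the topology, we must exclude large faces and short separating cycles in $G_n$.

\begin{lem}\label{lem:faces}
With probability tending to one, all faces of $G_n$ have degree at most $C\log n$.
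\end{lem}
\begin{proof}
Faces of $G_n$ are vertices of $M_n$. Let $o$ be the origin of the root edge of $M(1,n+1)$. Repeatedly delete a boundary edge incident to $o$, now always keeping the component of $o$. The formulas \eqref{eq:steps} still apply, and the degree of $o$ is the number of steps needed to isolate it.

From size $(\ell,m)$ with $\ell\ge2$, the next step isolates $o$ with probability
\[
\frac{W(\ell-1,m-1)}{W(\ell,m)}\ge\frac18\,\bQ_{\ell+1,m+1}\{\tau_1=1\}\ge c,
\]
by \eqref{eq:W} and Lemma~\ref{lem:forest}(b). From size $(1,m)$ with $m$ large, the perimeter increases with probability at least $c$, by \eqref{eq:w}. If $m$ is bounded, so is the number of remaining steps. Thus $\p{\deg(o)>k}\le Ce^{-ck}$, and the lemma follows by re-rooting and a union bound.
\end{proof}

Say that an edge $g$ is \emph{$(r,s)$-pinched} if there is a simple cycle of $G_n$ whose edges all lie in $B_r(g)$, and each of whose two sides contains an edge at distance at least $s$ from $g$. Cycles of length one or two are allowed.

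\begin{prop}\label{prop:pinch}
For every $\rho\in(0,1]$,
\[
\lim_{\eps\to0}\limsup_{n\to\infty}\p{\text{some edge is }(\eps n^{1/d},\rho n^{1/d})\text{-pinched}}=0 .
\]
\end{prop}
\begin{proof}
Fix $x\ge1$, and let $\cG$ be the event in Theorem~\ref{thm:lower}, which does not depend on the root. In this proof constants may depend on $x$ and $\rho$. There is $c_*\in(0,1)$ such that on $\cG$,
\begin{equation}\label{eq:mass}
|B_{sn^{1/d}}(g)|\ge c_*s^{d+1}n\qquad\text{for all }g\text{ and all }s\in(0,1].
\end{equation}
We first show that if $\eps$ is small, $n$ is large in terms of $\eps$, and $r=\eps n^{1/d}$, then
\begin{equation}\label{eq:weighted}
\bE\left[\mathbf 1_\cG\,\I{g_0\text{ is }(r,\rho n^{1/d})\text{-pinched}}\,\frac n{|B_{3r}(g_0)|}\right]\le C\eps^{1/7}.
\end{equation}
Explore $M(1,n+1)$ with threshold $v=c_*\eps^{d+1}n$, and let $\delta=c_*(\rho/2)^{d+1}$. Let $t$ be the first time with $H_t>r$, or the final time if there is none. Faces exposed before time $t$ have labels at most $r+1$. So if an edge $u$ has label greater than $s+r+1$, then no edge of $B_s(u)$ touches an exposed face or the root face. As $B_s(u)$ is connected, it lies in a single piece at time $t$. On $\cG$ this has two consequences.

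First, by \eqref{eq:mass}, all edges in pieces with fewer than $v$ edges have labels at most $2r+1$. Since also $|B_r(g_0)|\ge v$, we get
\[
|B_{3r}(g_0)|\ge\max(v,\Gamma_i-1)\ge(v+\Gamma_i)/3\qquad(i\le t).
\]

Second, suppose that $g_0$ is pinched, with distant edges $u_1,u_2$ on the two sides of the cycle. The ball of radius $\rho n^{1/d}/2$ around each of them has at least $\delta n$ edges and lies in a single piece. These pieces cannot both be $\fm_t$. Indeed, $\fm_t$ is either a single edge, or a connected map with all labels greater than $r$, and in the latter case it does not cross the cycle. So $\Delta_i>\delta n$ for some $i<t$.

By these two facts and Lemma~\ref{lem:step}(d), the left side of \eqref{eq:weighted} is at most
\begin{equation}\label{eq:sum}
C\,\bE\sum_i\I{H_i\le r,\ N_i\ge\delta n}\,\frac{P_i^{1/2}\min(1,P_in^{-1/\alpha})}{v+\Gamma_i}.
\end{equation}
Since $\gamma_i\le v$, we have $\sum_i\gamma_i/(v+\Gamma_i)\le2\log(1+(n+1)/v)\le C\log(1/\eps)$. So by Lemma~\ref{lem:step}(b), for any stopping time $S$,
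\begin{equation}\label{eq:log}
\bE\Big[\sum_{i\ge S}\I{N_i\ge\delta n}\frac{\min(P_i,v^{1/\alpha})^{1/2}}{v+\Gamma_i}\,\Big|\,\cF_S\Big]\le C\log(1/\eps).
\end{equation}

Let $b=r^{1/(\theta-1)}=\eps^{1/(\theta-1)}n^{1/\alpha}$, so that $v^{1/\alpha}\asymp\eps^{1/\alpha}b$. For each dyadic $L\ge1$, consider the terms of \eqref{eq:sum} with $L\le P_i<2L$. For these,
\[
P_i^{1/2}\le C\eps^{-1/3}\max(1,L/b)^{1/2}\min(P_i,v^{1/\alpha})^{1/2}.
\]
Apply \eqref{eq:log} at the first time $S$ with $P_S\ge L$. There are no such terms unless $H_S\le r$ and $N_S\ge\delta n$, and Proposition~\ref{prop:high} bounds the probability of this event. Hence \eqref{eq:sum} is at most
\[
C\eps^{-1/3}\log(1/\eps)\sum_L\min(1,b/L)^{(\theta-1)/2}\min(1,Ln^{-1/\alpha}).
\]
The sum over dyadic $L$ is at most $C(bn^{-1/\alpha})^{(\theta-1)/2}=C\eps^{1/2}$. This proves \eqref{eq:weighted}.

Now let $s_k=7^{-k}n^{1/d}$, and let $J$ be a large integer. Suppose that $\cG$ occurs and that $g$ is $(s_{2J},\rho n^{1/d})$-pinched. By \eqref{eq:mass},
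\[
\prod_{k=J+1}^{2J}\frac{|B_{s_k}(g)|}{|B_{7s_k}(g)|}=\frac{|B_{s_{2J}}(g)|}{|B_{s_J}(g)|}\ge c_*7^{-2J(d+1)},
\]
so for some $k$ the corresponding factor is at least $c=c_*7^{-2(d+1)}$. For this $k$, every $g'\in B_{s_k}(g)$ is $(2s_k,\rho n^{1/d}/2)$-pinched, and $B_{6s_k}(g')\subset B_{7s_k}(g)$. Therefore
\[
\sum_{k=J+1}^{2J}\sum_{g'}\frac{\I{g'\text{ is }(2s_k,\rho n^{1/d}/2)\text{-pinched}}}{|B_{6s_k}(g')|}\ge c .
\]
By \eqref{eq:reroot}, and \eqref{eq:weighted} with $\rho/2$ in place of $\rho$, for large $n$ the probability that this holds together with $\cG$ is at most $C\sum_{k>J}7^{-k/7}$. Let $J\to\infty$, and then $x\to\infty$.
\end{proof}

\subsection{The limit spaces}
The last step follows Miermont's proof \cite{Mie} for quadrangulations. It uses the following theorem of Whyburn and Begle \cite{Beg}, in the form stated in \cite{Mie}.

\begin{thm}\label{thm:WB}
Let $\Sigma_n$ be compact length spaces homeomorphic to the two-dimensional sphere, converging in the Gromov--Hausdorff sense to a space $X$ with more than one point. Suppose that for every $\rho>0$ there is $\eps>0$ such that, for all large $n$, every loop in $\Sigma_n$ of diameter at most $\eps$ is null-homotopic in its $\rho$-neighbourhood. Then $X$ is homeomorphic to the sphere.
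\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X_n$ be the edge set of $G_n$, with the uniform measure and with distances divided by $n^{1/d}$. Matching each edge with a random endpoint shows that $X_n$ is at Gromov--Hausdorff--Prokhorov distance $O(n^{-1/d})$ from the space in the theorem. So we may work with $X_n$.

\emph{Tightness.} On the event of Theorem~\ref{thm:lower}, a packing argument shows that for each $u\in(0,1]$, the space $X_n$ is covered by at most $1/u$ closed balls of radius $2C(x+\log(1/u))u^{1/d}$. The metric probability spaces with this property form a compact set \cite{ADH}, so the sequence is tight. Moreover, any subsequential limit $(X,D,\pi)$ lies in this set with probability at least $1-e^{-x}$. Hence $X$ almost surely has upper Minkowski dimension at most $d$.

\emph{Dimension.} Let $U$ be sampled from $\pi$, and write $B(U,s)$ for the open ball in $X$. By re-rooting invariance, $g_0$ is a uniform point of $X_n$. So Theorem~\ref{thm:upper} gives, in the limit,
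\[
\p{\pi(B(U,s))>y(2s)^d}\le Cy^{-1/4}\qquad(s>0,\ y\ge1).
\]
Take $s=2^{-k}$ and $y=k^8$, and apply the Borel--Cantelli lemma. Almost surely, for $\pi$-almost every $u$, we have $\pi(B(u,2^{-k}))\le k^82^{d-dk}$ for all large $k$. By the mass distribution principle, $X$ has Hausdorff dimension at least $d$. Both dimensions therefore equal $d$, and $X$ is not a point.

\emph{Topology.} Give each edge of $G_n$ length one, fill each face of degree $k$ with a round hemisphere whose equator has length $k$, and divide all lengths by $n^{1/d}$. The result is a length space $\Sigma_n$ homeomorphic to the sphere. The hemispheres create no shortcuts between points of $G_n$. By Lemma~\ref{lem:faces}, the largest diameter $D_n$ of a closed face tends to zero in probability.

By Proposition~\ref{prop:pinch}, we may choose $\eps_k\in(0,1/k]$ so that the event $A_{n,k}$ that some edge is $(\eps_kn^{1/d},n^{1/d}/k)$-pinched satisfies $\limsup_n\p{A_{n,k}}\le2^{-k}$. Pass to a further subsequence and use Skorokhod's theorem. We may then assume that almost surely $X_n\to X$, $D_n\to0$, and each indicator $\mathbf 1_{A_{n,k}}$ converges. In particular $\Sigma_n\to X$. By the Borel--Cantelli lemma, almost surely, for every large $k$ the event $A_{n,k}$ fails for all large $n$.

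Fix such a $k$, take $n$ large, and consider a loop in $\Sigma_n$ of diameter at most $\eps_k/2$. Within the closed faces that it meets, it is homotopic to a closed walk in the connected subgraph $\Lambda$ of $G_n$ formed by their boundaries. Fix an edge $g$ of $\Lambda$. All edges of $\Lambda$ lie in $B_{\eps_kn^{1/d}}(g)$, and $g$ is not pinched. So every simple cycle of $\Lambda$ bounds a disc all of whose edges are within distance $n^{1/d}/k$ of $g$. This disc lies in the $(2/k)$-neighbourhood of the loop. Conjugates of simple cycles generate the fundamental group of $\Lambda$, so the loop is null-homotopic in that neighbourhood. Theorem~\ref{thm:WB} now completes the proof.
\end{proof}

\section{Conclusion}\label{sec:conc}
We end with some questions that our results leave open.
\begin{enumerate}
\item Is the subsequential limit unique, and does it depend on $q$ only through $\alpha$ and a scale factor? For $\alpha=2$ it should be the Brownian sphere. For $\alpha<2$ it is natural to compare it with the spaces constructed in \cite{Kam}.

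\item We conditioned on the number of edges, assumed aperiodicity, and allowed no slowly varying correction in the tail of $\mu$. We expect that none of these choices matters. Allowing odd degrees seems harder, because \eqref{eq:W} and Lemma~\ref{lem:super} rest on Tutte's product formula.

\item The bounds of \cite{AB} need no assumption on the offspring law. Is there a planar counterpart? For instance, does a uniformly random planar map with $n$ edges and with prescribed even vertex degrees, all at least four, always have expected diameter $O(n^{1/4})$? Proposition~\ref{prop:ht} is deterministic and applies in that setting, but Lemma~\ref{lem: forest}(c) would need a replacement that depends on the degrees.
\end{enumerate}

\end{document}
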